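\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{quest*}{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\Gamma}
\newcommand{\mc}{\mathcal}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\sq}{\subseteq}
\newcommand{\gate}{\mathfrak{g}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\Sal}{\mathbb{S}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\lk}{lk}

\begin{document}

\title{Special quotients and divisible covers \\ of special cube complexes}
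\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Wise's Special Quotient Theorem for all compact special groups, with no assumption of hyperbolicity or malnormality. Given finitely many convex-cocompact subgroups, killing suitable finite-index subgroups of them gives a virtually compact special group.

We also show that every compact special cube complex has a divisible finite cover, answering a question of Fioravanti. Hence every compact special group is virtually the fixed subgroup of an involution of a right-angled Artin group.

Both results come from a construction of finite covers in which every configuration of boundedly many elevations of given convex subcomplexes lifts to the universal cover.
\end{abstract}

\maketitle

\section{Introduction}

Let $Q$ be a compact special cube complex in the sense of Haglund and Wise \cite{HW08}, with fundamental group $G$ and universal cover $X$. Separability often lets one remove an unwanted intersection between subcomplexes of $Q$ by passing to a finite cover. However, the subcomplexes grow and multiply in the cover, where they can have new unwanted intersections. In this paper we construct covers in which this does not happen, and we apply them to two problems.

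The first concerns automorphisms of right-angled Artin groups (RAAGs). Fioravanti \cite{Fio} identified the fixed subgroups of their finite-order pure untwisted automorphisms with the fundamental groups of \emph{divisible} compact special cube complexes. To understand how large this class is, he asked whether every compact special cube complex has a divisible finite cover.

The second concerns quotients. Wise's Special Quotient Theorem \cite[Chapter~12]{Wise} says that a hyperbolic virtually special group remains virtually special after killing suitable finite-index subgroups of finitely many quasiconvex subgroups. Its malnormal version is a central ingredient in the proof of the Virtual Haken Conjecture \cite{Agol}. That version was reproved by Agol, Groves and Manning \cite{AGM16}, and extended to relatively hyperbolic groups by Einstein \cite{Ein}. These arguments use small cancellation or Dehn filling, and so depend on negative curvature.

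Our main result removes this dependence. A subgroup of $G$ is \emph{convex-cocompact} if it acts cocompactly on a convex subcomplex of $X$.

\begin{thmintro}\label{A}
Let $G$ be the fundamental group of a compact special cube complex, and let $H_1,\dots,H_k\leq G$ be convex-cocompact. Every finite-index subgroup of $G$ contains a finite-index normal subgroup $N'\lhd G$ such that
\[ G/\ncl{H_1\cap N',\dots,H_k\cap N'} \]
is virtually compact special.
\end{thmintro}

In particular, these quotients are linear over $\Z$ and residually finite. The $H_i$ need not be malnormal or Morse, and they may have infinite height. For instance, $G$ can be any RAAG, and the $H_i$ can include all hyperplane stabilisers. Convex-cocompactness cannot be weakened to finite generation, because of the special Rips construction of \cite{HW08}.

Next we answer Fioravanti's question. A compact special cube complex is \emph{strongly divisible} if each vertex can be cut off, by a family of pairwise-disjoint hyperplanes, from any other vertex and from any hyperplane half-carrier not containing it. This implies divisibility \cite[Section~3.1]{Fio}.

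\begin{thmintro}\label{B}
Every compact special cube complex $Q$ has a finite regular cover $Q'$ that is strongly divisible and has no more than $\dim Q$ pairwise-crossing hyperplanes. Consequently:
\begin{enumerate}
\item $\pi_1(Q')$ is isomorphic to the fixed subgroup of a pure untwisted involution of a RAAG;
\item $\pi_1(Q')$ is a convex-cocompact subgroup of a RAAG of dimension $\dim Q$.
\end{enumerate}
\end{thmintro}

Both theorems rest on the following one. A \emph{convex system} is a $G$--invariant, locally finite family of nonempty convex subcomplexes of $X$. Such a family has finitely many orbits, and each of its elements has a cocompact stabiliser.

\begin{thmintro}\label{C}
Let $\mc P$ be a convex system and let $n\geq 1$. Every finite-index subgroup of $G$ contains a finite-index normal subgroup $N\lhd G$ with the following properties.
\begin{enumerate}
\item Distinct $N$--translates of an element of $\mc P$ are disjoint.
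\item Any family of at most $n$ orbits of $N$ in $\mc P$ admits representatives that intersect exactly when their images in $N\backslash X$ intersect.
\end{enumerate}
\end{thmintro}

Compare this with the separability of products of subgroups, due to Ribes and Zalesskii for free groups \cite{RZ} and to Shepherd for convex-cocompact subgroups of special groups \cite{She}. Separability excludes from a finite cover those cycles of subcomplexes that have no counterpart in $X$. Theorem~\ref{C} lifts the given configuration itself. For free groups, exact statements of this kind are due to Otto \cite{Otto} and to Auinger, Bitterlich and Otto \cite{ABO}. For cubulated hyperbolic groups, Bustamante, Reyes and Riolo \cite[Theorem~E]{BRR} use iterated Dehn filling to find finite quotients preserving pairwise intersections of given quasiconvex subgroups. Our treatment of the hyperbolic case uses the same induction on height, which goes back to \cite{AGM09}. In particular, the hyperbolic Malnormal Special Quotient Theorem is an input to this paper.

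To prove Theorem~\ref{C}, we add the generators of a RAAG one at a time, reducing each step to a virtually free group. To prove Theorem~\ref{A}, we use that a vertex of the resulting cover is determined by the complementary regions of hyperplanes that contain it. We then allow formal linear combinations of nearby regions as new vertices. This gives a special cube complex, loosely inspired by the hosts of \cite{Fio} and by Wise's use of homology covers to build walls. Its fundamental group turns out to have finite index in the required quotient.

Theorem~\ref{A} assumes that $G$ is special rather than virtually special, and it provides particular subgroups $N'$. We leave the following open.

\begin{quest*}
Does Theorem~\ref{A} hold for virtually compact special groups, without first passing to a finite-index subgroup?
\end{quest*}

\section{Preliminaries}

\subsection{Cube complexes}\label{subsec:cc}

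We use the combinatorial metric on CAT(0) cube complexes, and the standard properties of intervals $[x,y]$, medians and convex hulls. The gate projection onto a convex subcomplex $P$ is denoted $\gate_P$.

Let $P,P'$ be convex. The hyperplanes crossing $\gate_P(P')$ are those crossing both $P$ and $P'$. If $P$ and $P'$ meet, then $\gate_P(P')=P\cap P'$. In general, take $z\in\gate_P(P')$ and $z'=\gate_{P'}(z)$. Then $d(z,z')=d(P,P')$, and the convex hull of $\gate_P(P')\cup\gate_{P'}(P)$ is a product $\gate_P(P')\times[z,z']$, called the \emph{bridge}. Two convex subcomplexes are \emph{parallel} if the same hyperplanes cross them.

\subsection{Special cube complexes}\label{subsec:special}

Throughout, $Q$ is compact and connected, with a fixed local isometry to the Salvetti complex $\Sal_\G$ of a RAAG $A=A_\G$. Thus $G\leq A$, and $X$ is a convex subcomplex of $\wt\Sal_\G$, whose vertex set is $A$. We call the vertices of $\G$ \emph{colours}. Every edge and hyperplane has a colour and an orientation, and $G$ preserves both.

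For a set $T$ of colours, $A_T$ is the subgroup it generates and $T^\perp$ is the set of colours adjacent to all those in $T$. For $g\in A$, set $g^\perp:=(\supp g)^\perp$. We need two standard facts about reduced words. If $u$ is the shortest element of $A_TuA_{T'}$, then every element of this double coset is a reduced product $\gamma u\beta$ with $\gamma\in A_T$ and $\beta\in A_{T'}$. Moreover,
\begin{equation}\label{eq:parabolic}
A_T\cap uA_{T'}u^{-1}=A_{T\cap T'\cap u^\perp}.
\end{equation}

The \emph{$T$--component} $X_T(x)$ is the convex subcomplex with vertex set $X\cap xA_T$. We have $X_{T\cup T^\perp}(x)=X_T(x)\times X_{T^\perp}(x)$. The half-carriers of a hyperplane of colour $c$ are $c^\perp$--components.

A \emph{$c$--region}, or region of colour $c$, is a $(\G-\{c\})$--component. The $c$--regions are the vertices of the tree $\mc T_c$ dual to the hyperplanes of colour $c$. A convex subcomplex projects to a subtree of $\mc T_c$. Two convex subcomplexes intersect if and only if their subtrees intersect for every $c$.

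\subsection{Convex systems}

The next lemma is a variation on the factor systems of \cite{BHS}.

\begin{lem}\label{lem:system}
For every convex system $\mc Y_0$, there are convex systems $\mc Y_0\sq\mc Y\sq\mc P$ such that:
\begin{enumerate}
\item $\mc P$ contains all $T$--components, and $\gate_P(P')\in\mc P$ for all $P,P'\in\mc P$;
\item $\mc Y$ contains all cubes (including vertices), is closed under parallelism, and contains $Y\cap X_T(y)$ whenever $y\in Y\in\mc Y$;
\item if $Y\in\mc Y$ and $I\sq X$ is convex, then $\gate_I(Y)$ is contained in an element of $\mc Y$;
\item each element of $\mc Y$ has the same $G$--stabiliser as some nonempty subcomplex of a cube or of an element of $\mc Y_0$.
\end{enumerate}
\end{lem}
\begin{proof}
The \emph{germ} of a subcomplex $P$ at a vertex $x\in P$ is the subset $x^{-1}P^{(0)}\sq A$. Consider the germs of $X$, of its cubes and of the elements of $\mc Y_0$, together with the subgroups $A_T$. Let $\mc F$ be the finite family of all intersections of these sets. Let $\mc P$ consist of the convex subcomplexes of $X$ all of whose germs lie in $\mc F$. Let $\mc Y$ consist of those elements of $\mc P$ that are parallel to a convex subcomplex of a cube or of an element of $\mc Y_0$. These are convex systems.

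Take $P,P',z,z'$ as in Subsection~\ref{subsec:cc} and set $T=(z^{-1}z')^\perp$. The set $z(z'^{-1}P'\cap A_T)$ spans a convex subcomplex $P''\sq X$ parallel to $P'\cap X_T(z')$. The description of the bridge gives $\gate_P(P')=P\cap P''$, which proves~(1).

If $P$ and $P'$ are parallel, they have the same germ at $z$ and $z'$, and $z^{-1}z'$ commutes with every element of this germ. Hence they have the same stabiliser. This proves~(2) and~(4). Now~(3) follows from the formula for gate projections above.
\end{proof}

\section{Lifting finite configurations}\label{sect:lifting}

In this section we prove Theorem~\ref{C}. Subsection~\ref{subsec:hyp} treats virtually free groups, Subsection~\ref{subsec:raag} deduces the case of RAAGs, and Subsection~\ref{subsec:covers} returns to cube complexes. We work with the following algebraic formulation.

\begin{defn}
Let $\mc L$ be a finite family of subsets of a group $B$. An epimorphism $\pi\colon B\to\overline B$ is \emph{$(\mc L,n)$--exact} if every $S\sq\overline B$ with $\#S\leq n$ has a section $s\colon S\to B$ such that
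\[ x^{-1}y\in\pi(L)\ \Longrightarrow\ s(x)^{-1}s(y)\in L\qquad\text{for all } x,y\in S \text{ and } L\in\mc L. \]
The family $\mc L$ is \emph{liftable} if, after adding to it any finite number of singletons, there is for every $n$ an $(\mc L,n)$--exact epimorphism onto a finite group.
\end{defn}

\begin{lem}\label{lem:formal}
\begin{enumerate}
\item[]
\item If $\pi$ is $(\mc L,n)$--exact and $\pi'$ is $(\pi(\mc L),n)$--exact, then $\pi'\pi$ is $(\mc L,n)$--exact.
\item A liftable family remains liftable if we add $L\cap L'$ or $aLb$, where $L,L'\in\mc L$ and $a,b\in B$.
\item If a liftable family contains a subgroup $B'$, then its elements that are contained in $B'$ form a liftable family in $B'$.
\item In a residually finite group, every finite family of finite sets is liftable.
\end{enumerate}
\end{lem}
\begin{proof}
Part~(1) and the case of intersections are immediate. For $aLb$, add the singletons $\{a\},\{b\}$ and lift $S\cup S\pi(a)\cup S\pi(b)^{-1}$. For~(3), a set $S\sq\pi(B')$ lifts into a single left coset of $B'$, and an element of $\ker\pi$ translates this coset to $B'$.

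For~(4), let $E$ be the union of the given sets and their inverses. Choose a finite quotient $\pi$ that is injective on products of at most $n$ elements of $E$. Join $x,y\in S$ by an edge if $x^{-1}y\in\pi(E)$, and lift a spanning forest of this graph. The remaining edges also lift, since each closes up a cycle of length at most $n$.
\end{proof}

\subsection{Hyperbolic groups}\label{subsec:hyp}

We recall what we need about Dehn filling. Let $B$ be hyperbolic and virtually compact special. Let $H\leq B$ be an infinite quasiconvex subgroup of infinite index. Then $H$ has finite height, and it induces a peripheral structure on $B$ in which it is fully relatively quasiconvex \cite[Appendix~A]{Agol}.

Let $\mc X\supseteq B$ be the associated cusped graph. Let $\mc X_H$ be the union of $H$ and of the horoballs with infinite $H$--stabiliser. Full relative quasiconvexity implies that $\mc X_H$ is $\lambda$--quasiconvex for some $\lambda$, and that it has finitely many $H$--orbits of vertices at each depth.

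\begin{thm}\label{thm:filling}
There is $\delta\geq0$ such that, for every finite set $E\sq B$, there is an epimorphism $\pi\colon B\to\overline B$ with the following properties.
\begin{enumerate}
\item The group $\overline B$ is hyperbolic and virtually compact special.
\item The subgroup $\pi(H)$ is quasiconvex, of strictly smaller height than $H$.
\item The map $\pi$ is injective on $E$, and $\pi(E-H)\cap\pi(H)=\emptyset$.
\item The graph $\overline{\mc X}=\ker\pi\backslash\mc X$ is $\delta$--hyperbolic.
\end{enumerate}
\end{thm}

Indeed, properties (2)--(4) hold for all sufficiently long $H$--fillings with finite-index filling kernels; see \cite[Appendix~A]{Agol} and \cite[Proposition~2.2 and Sections~3--4]{GM}. Such fillings exist because $B$ is residually finite. Property~(1) holds once the kernels lie in certain finite-index subgroups of the peripheral groups, by the Malnormal Special Quotient Theorem \cite[Theorem~12.2]{Wise}, \cite{AGM16}.

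\begin{prop}\label{prop:hyp}
If $H$ is a quasiconvex subgroup of a hyperbolic, virtually compact special group $B$, then $\{H\}$ is liftable.
\end{prop}
\begin{proof}
If $H$ is finite, use Lemma~\ref{lem:formal}(4). If $H$ has finite index, use the same argument with a kernel contained in $H$. Otherwise, fix $n$ and finitely many singletons. By induction on height and Lemma~\ref{lem:formal}(1), it suffices to show that the map $\pi$ of Theorem~\ref{thm:filling} is exact for these data when $E$ is large. Set $K=\ker\pi$, and fix $r$ large in terms of $\delta,\lambda,n$.

\smallskip
{\bf Claim.} \emph{If $E$ is large enough, every $g\in K$ with $d(\mc X_H,g\mc X_H)\leq 2r+1$ lies in $H$.}

\smallskip
\emph{Proof of Claim.} The inequality is witnessed by vertices of depth at most $4r+2$. Indeed, deeper witnesses lie in a common horoball, which is then contained in both $\mc X_H$ and $g\mc X_H$. Hence $g\in HE_0H$ for a finite set $E_0$ independent of $\pi$. If $E\supseteq E_0$, Theorem~\ref{thm:filling}(3) gives $g\in H$.\hfill$\blacksquare$

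\smallskip
Let $\overline{\mc X}_H$ be the image of $\mc X_H$. Consider a path in the $r$--neighbourhood of $\overline{\mc X}_H$, with endpoints in $\overline{\mc X}_H$. By the Claim, a lift of this path that starts in $\mc X_H$ also ends in $\mc X_H$.

It follows that $\overline{\mc X}_H$ is $\lambda$--quasiconvex. To see this, join two of its vertices by a sequence $z_0,\dots,z_m\in\overline{\mc X}_H$ with steps at most $2\lambda+1$. Suppose that geodesics from $z_0$ to $z_j$ stay within $\lambda$ of $\overline{\mc X}_H$. Then a geodesic from $z_0$ to $z_{j+1}$ stays within $r$ of it. It therefore lifts to a geodesic with endpoints in $\mc X_H$, and so stays within $\lambda$ as well.

Now let $S\sq\overline B$ have at most $n$ elements. There is a tree in $\overline{\mc X}$ containing $S$, in which distances between points of $S$ exceed the true ones by at most a constant depending on $\delta$ and $n$ \cite[Section~6]{Bow}. Lift this tree to $\mc X$, obtaining a section $s$.

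If $x^{-1}y\in\pi(H)$, the path from $x$ to $y$ in the tree is uniformly close to a geodesic, so it stays within $r$ of $x\overline{\mc X}_H$. Hence $s(x)^{-1}s(y)$ lies in $\mc X_H\cap KH$, which equals $H$ by the Claim. If $x^{-1}y=\pi(e)$ for one of the given singletons $\{e\}$, then $s(x)^{-1}s(y)$ and $e$ lie in a finite set independent of $\pi$. They are equal once $E$ contains this set.
\end{proof}

\begin{cor}\label{cor:vfree}
In a finitely generated virtually free group $B$, every finite family of cosets of finitely generated subgroups is liftable.
\end{cor}
\begin{proof}
Let $H_1,\dots,H_k$ be the subgroups and set $H_0=B$. Let $B^+$ be the free product of $B$ with the free group on $t_0,u_0,\dots,t_k,u_k$. The subgroup $H$ generated by all $t_iH_it_i^{-1}$ and $u_iH_iu_i^{-1}$ is quasiconvex, since $B^+$ is virtually free. In the normal form of an element of $t_i^{-1}Ht_i-H_i$, the first free letter is $t_i^{-1}$, and likewise for $u_i$. Thus $H_i=t_i^{-1}Ht_i\cap u_i^{-1}Hu_i$. Now apply Proposition~\ref{prop:hyp} and parts~(2) and~(3) of Lemma~\ref{lem:formal}.
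\end{proof}

\subsection{Right-angled Artin groups}\label{subsec:raag}

Let $Y\to\Sal_\G$ be a local isometry, with $Y$ compact and possibly disconnected. For vertices $p,q\in Y$, let $L(p,q)\sq A$ be the set of elements represented by paths from $p$ to $q$. This is either empty or a coset of a finitely generated subgroup. By convexity, \emph{every} reduced word for an element of $L(p,q)$ labels a path from $p$ to $q$. Let $\mc L(Y)$ be the family of all these sets.

\begin{prop}\label{prop:raag}
The family $\mc L(Y)$ is liftable in $A$.
\end{prop}
\begin{proof}
We use induction on the number of colours, the trivial group being the base case. By adding components to $Y$, we may assume that $\mc L(Y)$ contains all subgroups $A_T$ and any given singletons. Fix $n$ and set $k=n^2(\#Y^{(0)})^2$.

Choose a colour $v$, and write $A_0=A_{\G-\{v\}}$ and $A_1=A_{\lk v}$. The sets $L(p,q)\cap A_0$ form the family associated with the preimage of $\Sal_{\G-\{v\}}$ in $Y$. By induction, there is a finite quotient $\pi\colon A_0\to\Phi$ that is exact for this family and for $n+4nk$ points. Extend it to
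\[ \pi\colon A\longrightarrow B:=\langle\,\Phi,v\mid [v,\pi(A_1)]=1\,\rangle. \]
The group $B$ is virtually free. By Corollary~\ref{cor:vfree} and Lemma~\ref{lem:formal}(1), it suffices to show that this extension is $(\mc L(Y),n)$--exact. Fix $S\sq B$ with $\#S\leq n$.

\smallskip
\emph{Strands.} For points of $B\times Y^{(0)}$, we call $(z,p)\xrightarrow{g}(z',p')$ a \emph{step} if $g\in L(p,p')$ and $z\pi(g)=z'$. Steps can be reversed and composed, and a step labelled by a reduced product factors accordingly. In particular, consecutive steps labelled $g$ and $h$ can be interchanged if $g\in A_{h^\perp}$.

For each $x,y\in S$ and $p,q$ with $x^{-1}y\in\pi(L(p,q))$, choose a sequence of one-letter steps from $(x,p)$ to $(y,q)$ with as few letters $v^{\pm1}$ as possible. We call it a \emph{strand}. There are at most $k$ strands.

Each strand traces a geodesic in the Bass--Serre tree of $B$. Otherwise it contains $v^\epsilon av^{-\epsilon}$, where $a\in L(r,r')\cap A_0$ for the relevant vertices $r,r'$, and $\pi(a)\in\pi(A_1)$. Exactness gives $a'\in L(r,r')\cap A_1$ with $\pi(a')=\pi(a)$. Since $v^\epsilon a'v^{-\epsilon}=a'$, this contradicts minimality.

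The vertices $x\Phi$, for $x\in S$, span a finite subtree. We call these vertices and the branch vertices of the subtree \emph{nodes}. They cut the subtree into fewer than $2n$ \emph{arcs}, which we orient away from a root node. Each arc is crossed by some strand, since $A\in\mc L(Y)$.

\smallskip
{\bf Claim.} \emph{Consider the portions of strands crossing a given arc, read in its direction. There is $w\in A-A_0$ such that the $i$--th portion can be replaced by three steps labelled $\alpha_i,w,\beta_i$, with $\alpha_i,\beta_i\in A_0$. Moreover, the points $e_i\in B$ at which the steps labelled $w$ begin lie in a single left coset of $\pi(A_{w^\perp})$.}

\smallskip
\emph{Proof of Claim.} We prove this for longer and longer initial segments of the arc. The condition $w\notin A_0$ is automatic, and it implies $A_{w^\perp}\leq A_1$. For a single edge, take $w=v^{\pm1}$.

Suppose that the statement holds for a segment, and add the next edge. The $i$--th portion now reads $\alpha_i,w,a_i,v^\epsilon$, where $a_i\in A_0$ and $\epsilon$ is independent of $i$. Let $f_i,f_i'\in B$ be the endpoints of the step $a_i$. The $f_i$ lie in one coset of $\pi(A_{w^\perp})$, and the $f_i'$ lie in one coset of $\pi(A_1)$. After a left translation, all these points lie in $\Phi$.

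Use exactness to lift them to $\wt f_i,\wt f_i'\in A_0$, and replace $a_i$ with $\wt f_i^{-1}\wt f_i'$. The $\wt f_i$ lie in one coset of $A_{w^\perp}$, and the $\wt f_i'$ lie in one coset of $A_1$. So all $a_i$ lie in one double coset $A_{w^\perp}uA_1$, with shortest element $u$.

Write $a_i=\gamma_iu\beta_i$ as a reduced product and set $d_i=\wt f_i\gamma_i$. Then $d_iu=\wt f_i'\beta_i^{-1}$, so~\eqref{eq:parabolic} gives
\[ d_i^{-1}d_j\in A_{w^\perp}\cap uA_1u^{-1}\leq A_{w'^\perp},\qquad\text{where } w':=wuv^\epsilon. \]
Interchange $w$ with $\gamma_i$, and $\beta_i$ with $v^\epsilon$. The portion now reads $\alpha_i\gamma_i,w',\beta_i$, and its middle step begins at $\pi(d_iw^{-1})$. Since $d_i^{-1}d_j$ commutes with $w$, these points lie in one coset of $\pi(A_{w'^\perp})$.\hfill$\blacksquare$

\smallskip
\emph{Superposing the nodes.} Apply the Claim to every arc. Mark the points of $S$ and all points $e_i$ and $e_i\pi(w)$. There are at most $n+4nk$ marked points, and each lies in a node. Each strand becomes a sequence of steps between marked points. A step either has its label in $A_0$, or crosses an arc with label $w^{\pm1}$.

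Choose a representative $b_\nu$ of each node $\nu$, starting arbitrarily at the root. Along an arc from $\nu$ to $\nu'$, set $b_{\nu'}=e_i\pi(w)e_i^{-1}b_\nu$. By the Claim, this does not depend on $i$. Thus
\[ b_{\nu'}^{-1}e_i\pi(w)=b_\nu^{-1}e_i\qquad\text{for all } i. \]
Let $\Sigma\sq\Phi$ be the set of all $b_\nu^{-1}z$, where $\nu$ is a node and $z\in\nu$ is marked. Let $s\colon\Sigma\to A_0$ be a section given by exactness.

Lift the representative of the root to $A$. Along an arc from $\nu$ to $\nu'$, define
\[ \wt b_{\nu'}=\wt b_\nu\,\sigma_iw\sigma_i^{-1},\qquad\text{where }\sigma_i:=s(b_\nu^{-1}e_i). \]
This is a lift of $b_{\nu'}$. It does not depend on $i$, because $\sigma_i^{-1}\sigma_j\in A_{w^\perp}$. Finally, lift each marked point $z\in\nu$ to $\wt z=\wt b_\nu\, s(b_\nu^{-1}z)$.

For a step from $(z,r)$ to $(z',r')$ inside a node, exactness gives $\wt z^{-1}\wt z'\in L(r,r')$. The same holds for a step across an arc, since the lift of $e_i\pi(w)$ is $\wt b_{\nu'}\sigma_i=\wt e_iw$. Multiplying along a strand gives $\wt x^{-1}\wt y\in L(p,q)$, as required.
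\end{proof}

\subsection{Finite covers}\label{subsec:covers}

Every convex-cocompact subgroup of $G$, including $G$ itself, is conjugate in $A$ to a subgroup of the form $L(p,p)$. So Proposition~\ref{prop:raag} and Lemma~\ref{lem:formal} give the following.

\begin{thm}\label{thm:algebraic}
Every finite family of cosets of convex-cocompact subgroups of $G$ is liftable in $G$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{C}]
Let $G_0$ be the given finite-index subgroup. Let $P_1,\dots,P_k$ represent the $G$--orbits in $\mc P$, and let $H_i$ be their stabilisers. Let $V$ be a finite set of vertices meeting every $G$--orbit. Let $\mc L$ consist of the left cosets of $G_0$ and of the finitely many cosets $fH_i$ such that $fP_i$ meets $V$. Let $N$ be the kernel of an $(\mc L,n+n^2)$--exact finite quotient $\pi$.

By exactness, disjoint elements of $\mc L$ have disjoint images. In particular $N\leq G_0$. Suppose that $aP_i$ and $gaP_i$ share a vertex $ux$, where $g\in N$, $u\in G$ and $x\in V$. Then $u^{-1}aH_i$ and $u^{-1}gaH_i$ belong to $\mc L$ and have the same image, so they coincide. This proves~(1).

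For~(2), let the given orbits be those of $a_jP_{i(j)}$. For each pair whose images meet, choose a vertex $ux$ projecting into the intersection, with $u\in G$ and $x\in V$. Take a section $s$ over all the $\pi(a_j)$ and $\pi(u)$. For either index $j$ in the pair, we have $\pi(u^{-1}a_j)\in\pi(fH_{i(j)})$ for some $f$ with $x\in fP_{i(j)}$. Hence $s(\pi(a_j))P_{i(j)}$ contains $s(\pi(u))x$. So the $s(\pi(a_j))P_{i(j)}$ are the required representatives.
\end{proof}

\section{Divisible covers}\label{sect:divisible}

In this section we develop a notion of convexity in the covers given by Theorem~\ref{C}, and we deduce Theorem~\ref{B}.

Fix $\mc Y\sq\mc P$ as in Lemma~\ref{lem:system}. Let $N$ be given by Theorem~\ref{C} for a large $n$, and set $Q'=N\backslash X$. A quantity is \emph{bounded} if it has a bound depending only on $\G$ and $\mc P$. Every argument below applies Theorem~\ref{C}(2) to boundedly many orbits, and we take $n$ larger than all these bounds.

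\subsection{Convexity in the cover}

A \emph{member} is an $N$--orbit in $\mc P$, viewed as a subcomplex of $Q'$. It is a \emph{$\mc Y$--member} if the orbit lies in $\mc Y$. By Theorem~\ref{C}(1), the member given by $P$ is an embedded copy of $\Stab_N(P)\backslash P$. The vertices, cubes, $T$--components $Q'_T(x)$ and regions of $Q'$ are members. We write $R_c(x)$ for the $c$--region through $x$.

To \emph{lift} a family of members will always mean to choose representatives as in Theorem~\ref{C}(2). We denote them with tildes. A lift of a family restricts to a lift of any subfamily. Lifting a member along with a cube and its vertices shows that members are full subcomplexes.

\begin{defn}
A nonempty full subcomplex $C\sq Q'$ is \emph{$k$--convex} if any two vertices $x,y\in C$ belong to a family of at most $k$ members such that, in every lift of this family, $[\wt x,\wt y]$ projects into $C$. We call the family a \emph{witness}. We say that $C$ is \emph{convex} if it is $k$--convex for a bounded $k$.
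\end{defn}

Members are $3$--convex, and convex subcomplexes are connected. A nonempty intersection of a $k$--convex and a $k'$--convex subcomplex is $(k+k')$--convex.

The \emph{shadow} $\sh(C)$ is the set of regions, of all colours, that meet $C$. If $C_1$ and $C_2$ intersect, let $C_1\vee C_2$ be the full subcomplex on the vertices all of whose regions lie in $\sh(C_1)\cup\sh(C_2)$.

\begin{lem}\label{lem:convex}
Let $C,C_1,C_2\sq Q'$ be convex.
\begin{enumerate}
\item Boundedly many pairwise-intersecting convex subcomplexes have a common vertex.
\item A vertex lies in $C$ if and only if all its regions lie in $\sh(C)$. In particular, $C$ is locally convex.
\item Lift boundedly many vertices of $C$, with witnesses for all pairs. Then the convex hull of the lifted vertices projects into $C$.
\item If $\sh(C_1)\cap\sh(C_2)$ contains regions of all colours, then $C_1\cap C_2$ is nonempty and has this set as its shadow.
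\item If $C_1\cap C_2\neq\emptyset$, then $C_1\vee C_2$ is convex.
\end{enumerate}
\end{lem}
\begin{proof}
For three subcomplexes in~(1), lift a vertex from each pairwise intersection, along with witnesses, and project their median. The general case follows by induction.

The intersection of the regions through a vertex $x$ is connected and has no edges, so it is $\{x\}$. Thus~(1) gives the first sentence of~(2). Local convexity follows, since every region meeting a cube contains either a given corner or a neighbour of that corner in the cube.

In~(3), every region meeting the hull meets an interval between two of the lifted vertices. So~(2) applies.

For~(4), choose for each $c$ a vertex of $C_1$ and a vertex of $C_2$ in a common $c$--region. Lift these vertices and regions, and form the two hulls as in~(3). Their subtrees meet in every $\mc T_c$, so the hulls meet. The statement on shadows now follows from~(1).

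For~(5), take $x,y\in C_1\vee C_2$. Choose bounded sets $F_i\sq C_i^{(0)}$ that share a vertex and whose union meets every region through $x$ or $y$. Lift all of these objects, with witnesses. In each $\mc T_c$, the subtrees spanned by $\wt F_1$ and $\wt F_2$ intersect, so their union contains the projection of $[\wt x,\wt y]$.
\end{proof}

\begin{lem}\label{lem:product}
For every vertex $x$ and set of colours $T$, we have $Q'_{T\cup T^\perp}(x)=Q'_T(x)\times Q'_{T^\perp}(x)$. A convex subcomplex containing $x$ meets this product in the product of its intersections with the factors. If $C_1,C_2$ are convex subcomplexes of the two factors, both containing $x$, then $C_1\times C_2=C_1\vee C_2$.
\end{lem}
\begin{proof}
Write $X_{T\cup T^\perp}(\wt x)=U_1\times U_2$ and $N_i=\Stab_N(U_i)$. Each $N_i$ acts trivially on the other factor. If $g\in N$ preserves the product, then the vertex $U_1\cap gU_2$ projects into $Q'_T(x)\cap Q'_{T^\perp}(x)$. This intersection is connected and has no edges, so it is $\{x\}$. Thus $U_1\cap gU_2=g_1\wt x$ for some $g_1\in N$. Theorem~\ref{C}(1) gives $g_1\in N_1$ and $g_1^{-1}g\in N_2$, which proves the splitting.

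A vertex $(u_1,u_2)$ lies in the same $c$--region as $u_1$ if $c\in T$, and as $u_2$ otherwise. So the remaining statements follow from Lemma~\ref{lem:convex}(2).
\end{proof}

\subsection{Divisibility and dimension}

\begin{proof}[Proof of Theorem~\ref{B}]
Take $\mc Y_0=\emptyset$. Let $C\sq Q'$ be a vertex or a half-carrier, and let $x\notin C$ be a vertex. By Lemma~\ref{lem:convex}(2), some region $R_c(x)$ misses $C$. The hyperplanes of colour $c$ adjacent to this region are pairwise disjoint and do not meet $C$. They separate $x$ from $C$, so $Q'$ is strongly divisible.

In both $Q'$ and $X$, two hyperplanes cross exactly when their colours are adjacent and their initial half-carriers meet. Lifting half-carriers, we see that $\dim Q+1$ pairwise-crossing hyperplanes of $Q'$ would give as many in $X$. This is impossible.

The fundamental group of a strongly divisible complex is the fixed subgroup of a pure untwisted involution of a RAAG \cite[Sections~3.1 and~3.3]{Fio}, which gives~(1). A special cube complex has a local isometry to the Salvetti complex of its crossing graph \cite{HW08}, which gives~(2).
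\end{proof}

\subsection{Fundamental groups of convex subcomplexes}

We need two more lemmas for the next section. Let $\Delta_c=N\backslash\mc T_c$. Its vertices are the $c$--regions of $Q'$, and its edges are the hyperplanes of colour $c$. The \emph{ends} of a hyperplane are its endpoints in $\Delta_c$. Let $\Delta_c(C)$ be the full subgraph on the $c$--regions in $\sh(C)$.

\begin{lem}\label{lem:graph}
Let $C$ be convex. Then $\Delta_c(C)$ is connected and $\pi_1(C)\to\pi_1(\Delta_c(C))$ is onto. The kernel is normally generated by the groups $\pi_1(C\cap R)$, where $R$ ranges over the $c$--regions meeting $C$.
\end{lem}
\begin{proof}
Suppose that both ends of a hyperplane $\hh$ meet $C$. Lift an edge dual to $\hh$, the two ends, and a vertex of $C$ in each end, along with a witness. The interval between the two vertices crosses a lift of $\hh$. Hence $\hh$ crosses $C$.

Moreover, $C$ has connected intersection with each region and each half-carrier that it meets. So cutting $C$ along the hyperplanes of colour $c$ gives a graph of connected spaces, with underlying graph $\Delta_c(C)$.
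\end{proof}

\begin{lem}\label{lem:generation}
\begin{enumerate}
\item[]
\item Let $C$ be convex and let $x\in C$. Suppose that each edge of $C$ lies in a convex subcomplex $W\sq C$ containing $x$. Then the groups $\pi_1(W,x)$ generate $\pi_1(C,x)$.
\item If $C_1,C_2$ are convex and $x\in C_1\cap C_2$, then $\pi_1(C_1,x)$ and $\pi_1(C_2,x)$ generate $\pi_1(C_1\vee C_2,x)$.
\end{enumerate}
\end{lem}
\begin{proof}
Part~(1) holds because any two of the $W$ have connected intersection containing $x$.

For~(2), set $C_0=C_1\cap C_2$. We first show that each edge $e\sq C_1\vee C_2$ lies in a product
\[ \Pi=\big(C_1\cap Q'_T(m)\big)\times\big(C_2\cap Q'_{T^\perp}(m)\big),\qquad m\in C_0. \]
Lift as in the proof of Lemma~\ref{lem:convex}(5). This gives intersecting convex subcomplexes $U_1,U_2\sq X$, projecting into $C_1,C_2$, such that $\wt e$ lies in the hull of $U_1\cup U_2$. Let $y,y'$ be the endpoints of $\wt e$, with $y$ at least as far from $U_1\cap U_2$ as $y'$. Let $\wt m$ be the gate of $y'$ in $U_1\cap U_2$. Then $\wt e\sq[\wt m,y]$.

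Every hyperplane separating $\wt m$ from $y$ crosses $U_1$ or $U_2$. Let $\hh_1,\hh_2$ be two such hyperplanes, where $\hh_1$ crosses $U_1$ and $\hh_2$ does not. We check that they cross. As seen from $\wt m$, the vertex $y$ is beyond both, and some vertex of $U_1$ is beyond $\hh_1$ only. If $\hh_1$ misses $U_2$, some vertex of $U_2$ is beyond $\hh_2$ only. Otherwise $\hh_1$ crosses $U_1\cap U_2$, so it is dual to $\wt e$, and $y'$ is beyond $\hh_2$ only.

Thus $[\wt m,y]$ is the product of an interval in $U_1$ and an interval in $U_2$. Taking $T$ to be the set of colours of the first interval, we obtain $\Pi$.

By Lemma~\ref{lem:product}, the products $\Pi$ are convex and lie in $C_1\vee C_2$. If two of them meet, their intersection is connected and meets $C_0$, by Lemma~\ref{lem:convex}(1). Hence every loop at $x$ is homotopic to a concatenation of paths, each lying in some $\Pi$ and having its endpoints in the connected set $\Pi\cap C_0$. Since $\pi_1(\Pi,m)$ is generated by its two factors, the result follows.
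\end{proof}

\section{Special quotients}\label{sect:quotients}

In this section we prove Theorem~\ref{A}. Subsection~\ref{subsec:cells} covers $Q'$ by convex subcomplexes called cells, and Subsection~\ref{subsec:loops} computes the images of their fundamental groups in the quotient. Subsection~\ref{subsec:host} builds the special cube complex.

Let $H_i$ act cocompactly on a convex subcomplex $Y_i\sq X$, so that $H_i$ has finite index in $\Stab_G(Y_i)$. Since $H_i$ is separable \cite{HW08}, we can shrink the given finite-index subgroup until its intersection with each $\Stab_G(Y_i)$ lies in $H_i$. Let $\mc Y_0$ consist of the translates of the $Y_i$. Choose $\mc Y,\mc P,N,Q'$ as in Section~\ref{sect:divisible}, with $N$ inside this subgroup. By Lemma~\ref{lem:system}(4) and Theorem~\ref{C}(1), each group $\Stab_N(Y)$ with $Y\in\mc Y$ is trivial or conjugate into some $H_i$.

Assign \emph{distinct} primes $p_c$ to the colours, and consider the finite group of $1$--chains
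\[ M=\bigoplus_c C_1(\Delta_c;\Z/p_c). \]
Counting hyperplane crossings with signs assigns an element $\mu(\gamma)\in M$ to each path $\gamma$ in $Q'$. This gives a homomorphism $\mu\colon N\to M$. Its kernel $N'$ is normal in $G$, because $G$ preserves colours and orientations. Set
\[ K:=\ncl{H_1\cap N',\dots,H_k\cap N'}=\big\langle\,\Stab_{N'}(Y)\mid Y\in\mc Y\,\big\rangle. \]
We will show that $N'/K$ is the fundamental group of a compact special cube complex.

We make two observations. First, the image in $N/K$ of the fundamental group of a $\mc Y$--member embeds in $M$, so it is abelian. Second, for every convex $C\sq Q'$, we have
\begin{equation}\label{eq:crt}
\mu(\pi_1(C))=\bigoplus_c Z_1(\Delta_c(C);\Z/p_c).
\end{equation}
Indeed, the left side surjects onto each summand by Lemma~\ref{lem:graph}, and the summands have coprime orders.

\subsection{Cells}\label{subsec:cells}

Two regions of $Q'$, of any colours, are \emph{close} if some $\mc Y$--member meets both. Regions that intersect are close. For a set $\mc Z$ of regions, let $\mc Z^*$ be the set of regions close to every element of $\mc Z$. Let $C(\mc Z)$ be the full subcomplex on the vertices all of whose regions lie in $\mc Z^*$.

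The size of $\mc Z$ is not bounded, so we cannot simply lift it. The next lemma gets around this.

\begin{lem}\label{lem:cells}
If $\mc Z^*$ contains regions of all colours, then $C(\mc Z)$ is convex, with a bound independent of $\mc Z$. Its shadow is $\mc Z^*$.
\end{lem}
\begin{proof}
Let $d$ bound the number of elements of $\mc P$ through a vertex. Fix a colour $c$. For a finite sequence $F$ of members, let $\sigma(F)$ be the set of $c$--regions meeting all its terms. Given a lift, the corresponding set in $X$ spans a subtree $\wt\sigma(F)\sq\mc T_c$. Call $F$ \emph{strict} if $\sigma(F)\neq\emptyset$ and each successive term of $F$ makes $\sigma$ strictly smaller.

\smallskip
{\bf Claim.} \emph{Strict sequences have length at most $d$.}

\smallskip
\emph{Proof of Claim.} Otherwise, lift a strict sequence $P_1,\dots,P_{d+1}$, along with regions certifying its strictness. The subtrees $\wt\sigma(P_1,\dots,P_j)$ are nonempty and strictly decreasing, so their edge sets strictly decrease. Set $P_1'=\wt P_1$ and $P_j'=\gate_{P'_{j-1}}(\wt P_j)$. The edges of the $j$--th subtree are the hyperplanes of colour $c$ that cross $P_j'$. So the $P_j'$ are $d+1$ distinct nested elements of $\mc P$, a contradiction.\hfill$\blacksquare$

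\smallskip
Let $x,y\in C(\mc Z)$. A \emph{chain} consists of $c$--regions $R_c(x)=R_0,\dots,R_m=R_c(y)$ and strict sequences $F_1,\dots,F_m$, with $R_{j-1},R_j\in\sigma(F_j)$. Its \emph{weight} is $\sum_j4^{-|F_j|}$. The empty sequence gives a chain of weight $1$. Choose a chain of least weight. By the Claim, it has $m\leq 4^d$.

We show that $\sigma(F_j)\sq\mc Z^*$ for all $j$. Suppose that some region in $\sigma(F_j)$ is not close to some $Z\in\mc Z$. Choose $\mc Y$--members $Y,Y'$ meeting $Z$, such that $Y$ meets $R_0$ and $Y'$ meets $R_m$. Every region meeting $Y$, $Z$ or $Y'$ is close to $Z$. So appending any of these three to $F_j$ makes $\sigma$ strictly smaller.

Lift the chain together with $Y,Z,Y'$. The geodesic from $\wt R_0$ to $\wt R_m$ in $\mc T_c$ is covered by the subtrees $\wt\sigma(F_i)$. It is also covered by the projections of $\wt Y,\wt Z,\wt Y'$. Hence it is covered by
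\[ \wt\sigma(F_j,Y),\quad\wt\sigma(F_j,Z),\quad\wt\sigma(F_j,Y')\quad\text{and the }\wt\sigma(F_i)\text{ with } i\neq j. \]
Cut the geodesic into segments lying in these subtrees, using each subtree at most once, and project to $Q'$. This gives a chain of smaller weight, a contradiction.

Now take $x$, $y$ and a least-weight chain for each colour. In any lift of this bounded family, each $c$--region meeting $[\wt x,\wt y]$ lies in some $\wt\sigma(F_j)$, and so projects into $\mc Z^*$. Thus the family is a witness, and $C(\mc Z)$ is convex whenever it is nonempty.

Finally, $C(\{Z\})$ contains every $\mc Y$--member meeting $Z$, so its shadow is $\{Z\}^*$. Nonemptiness and the description of the shadow for general $\mc Z$ follow by induction on $\#\mc Z$, using Lemma~\ref{lem:convex}(4) and the uniform bound just proved.
\end{proof}

A \emph{clique} is a set of pairwise-close regions in which every colour occurs. A maximal clique $D$ satisfies $D=D^*$. More generally, suppose that a clique $D$ is an intersection of maximal cliques $D_i$. Then $D=(\bigcup D_i)^*$. By Lemma~\ref{lem:cells}, the vertices all of whose regions lie in $D$ span a convex subcomplex $C_D$ with shadow $D$. We call $C_D$ a \emph{cell}.

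\subsection{Loops in a cell}\label{subsec:loops}

\begin{prop}\label{prop:loops}
If $\gamma$ is a loop in a cell and $\mu(\gamma)=0$, then $\gamma$ represents an element of $K$.
\end{prop}
\begin{proof}
Let $C=C_D$ be the cell, and let $\Theta$ be the image of $\pi_1(C)$ in $N/K$. A \emph{trace} is a nonempty intersection of $C$ with a member. Traces are convex, and $C$ itself is a trace.

Let $Z$ be a trace, let $x\in Z$, and let $T$ be the set of colours of the edges of $Z$. Set $Z^\perp=C\cap Q'_{T^\perp}(x)$. By Lemma~\ref{lem:product}, the cell contains $Z\times Z^\perp$. We call the subcomplexes $Z\times\{t\}$, for vertices $t\in Z^\perp$, the \emph{copies} of $Z$. They do not depend on $x$. By Lemma~\ref{lem:system}(2), if one copy lies in a $\mc Y$--member, then so does every copy.

Say that $Z$ is \emph{basic} if every region in $D$ meets a $\mc Y$--member containing a copy of $Z$. In particular, a basic trace lies in a $\mc Y$--member.

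\smallskip
{\bf Claim~1.} \emph{If $Z$ is basic, then the image of $\pi_1(Z)$ is central in $\Theta$.}

\smallskip
\emph{Proof of Claim~1.} Let $e$ be an edge of $C$. For each region through an endpoint of $e$, choose a $\mc Y$--member $V_i$ that meets it and contains a copy $Z\times\{t_i\}$. By Lemma~\ref{lem:convex}(1), the region also meets $V_i\cap C$. Therefore
\[ W=Z^\perp\vee(V_1\cap C)\vee\dots\vee(V_r\cap C) \]
is a convex subcomplex of $C$ containing $x$ and $e$.

By Lemma~\ref{lem:generation}, the group $\pi_1(C,x)$ is generated by loops in $Z^\perp$ and by loops $\eta\lambda\eta^{-1}$, where $\eta$ joins $x$ to some $t_i$ in $Z^\perp$ and $\lambda$ lies in $V_i$. A loop $\zeta$ in $Z$ commutes with the loops of the first kind. Moreover, $\eta^{-1}\zeta\eta$ is homotopic to $\zeta\times\{t_i\}$. This loop lies in $V_i$, so it commutes with $\lambda$ modulo $K$.\hfill$\blacksquare$

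\smallskip
{\bf Claim~2.} \emph{If $Z=P\cap C$ is not basic, then $\pi_1(Z)$ is normally generated by the fundamental groups of traces properly contained in $Z$.}

\smallskip
\emph{Proof of Claim~2.} We first find $R\in D$ such that no copy of $Z$ lies in $R$, nor in a $\mc Y$--member meeting $R$. If the copies of $Z$ lie in $\mc Y$--members, any region showing that $Z$ is not basic will do. Otherwise $Z$ is not a vertex, and we take any $R\in D$ whose colour lies in $T$.

Let $e$ be an edge of $Z$. Let $R_1,\dots,R_r$ be the regions through $x$ or through an endpoint of $e$. Since $D$ is a clique, some $\mc Y$--member $V_i$ meets $R$ and $R_i$.

We may assume that $V_i$ also meets $C$. Indeed, lift $R,R_i,V_i$, a vertex of $C\cap R$ and a vertex of $C\cap R_i$, along with a witness. The gate projection of $\wt V_i$ to the interval between the two vertices meets $\wt R$ and $\wt R_i$. It lies in an element of $\mc Y$ by Lemma~\ref{lem:system}(3), and we use this element instead.

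By Lemma~\ref{lem:convex}(1), there are vertices $a_i\in V_i\cap R\cap C$ and $b_i\in V_i\cap R_i\cap C$. Set $V_0=R$ and $a_0=a_1$. Lift $P$, $x$, the endpoints of $e$ and all $R_i,V_i,a_i,b_i$, along with witnesses for $C$. Let $U$ be the hull of the lifted vertices, which projects into $C$. Write $\gate=\gate_{\wt P}$. Since $U$ meets $\wt P$, we have $\gate(U)\sq U$.

Let $Z_i\sq Z$ be the trace of the member given by $\gate(\wt V_i)$, for $0\leq i\leq r$. For $i\geq1$, the vertex $\gate(\wt a_i)$ projects into $Z_0\cap Z_i$, and $\gate(\wt b_i)$ projects into $Z_i\cap R_i$. So $Z_0\vee\dots\vee Z_r$ is a convex subcomplex of $Z$ containing $x$ and $e$. By Lemma~\ref{lem:generation}, it remains to check that $Z_i\neq Z$.

Let $z=\gate(\wt a_i)$, and let $z'$ be its gate in $\wt V_i$. Both vertices lie in $U$. Consider the bridge $\gate(\wt V_i)\times[z,z']$, whose end over $z'$ lies in $\wt V_i$. If $Z_i=Z$, then every colour in $T$ occurs in $\gate(\wt V_i)$, so the colours of $[z,z']$ lie in $T^\perp$. Translating paths in $Z$ across the bridge then shows that $V_i$ contains a copy of $Z$. This contradicts the choice of $R$.\hfill$\blacksquare$

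\smallskip
By Claim~2 and induction on size, the fundamental group of every trace is normally generated by those of the basic traces inside it. Apply this to $C$. By Claim~1, the group $\Theta$ is abelian, and it is generated by subgroups on which $\mu$ is injective. Hence $\Theta=\bigoplus_c\Theta_c$, where $\Theta_c$ is an elementary abelian $p_c$--group.

Next apply it to $C\cap R$, where $R\in D$ is a $c$--region. A basic trace inside $R$ has no edges of colour $c$, so its image in $\Theta$ has order prime to $p_c$. Thus $\pi_1(C\cap R)$ maps trivially to $\Theta_c$. By Lemma~\ref{lem:graph}, the map $\pi_1(C)\to\Theta_c$ factors through $Z_1(\Delta_c(C);\Z/p_c)$. It follows that $\pi_1(C)\to\Theta$ factors through $\mu$.
\end{proof}

\subsection{A special cube complex for the quotient}\label{subsec:host}

Fix a vertex $o\in Q'$. For $m=(m_c)\in M$, consider the $0$--chains
\[ \xi_c(m)=R_c(o)+\partial m_c\in C_0(\Delta_c;\Z/p_c). \]
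Let $\supp m$ be the set of regions with nonzero coefficient in one of these chains. It contains regions of all colours, since the coefficients of each $\xi_c(m)$ add up to $1$.

For a hyperplane $\hh$ of $Q'$ of colour $c$, let $S_\hh$ be the cone on $\Z/p_c$, that is, a star with $p_c$ leaves. We identify $M$ with the set of vertices of $\prod_\hh S_\hh$ all of whose coordinates are leaves.

For a clique $D$, let $M_D\leq M$ be generated by the hyperplanes with both ends in $D$. A \emph{chart} is a pair $(D,\beta)$, where $D$ is a maximal clique and $\beta=m+M_D$ for some $m$ with $\supp m\sq D$. The \emph{box} of the chart is the product of the stars $S_\hh$, for those $\hh$ with both ends in $D$, and of the leaves $\{m_\hh\}$, for all other $\hh$. Define $\wh Q\sq\prod_\hh S_\hh$ to be the union of all boxes.

\begin{lem}\label{lem:special}
The compact cube complex $\wh Q$ is special.
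\end{lem}
\begin{proof}
Let $u$ be a vertex of $\prod_\hh S_\hh$. Obtain $m\in M$ by replacing each central coordinate of $u$ with a leaf. Define $\supp u$ to consist of $\supp m$ and the ends of those $\hh$ at which $u$ is central. This does not depend on the chosen leaves. We have $u\in\wh Q$ exactly when $\supp u$ is a clique. A cube lies in $\wh Q$ exactly when its vertex with the most central coordinates does.

It follows that edges of $\wh Q$ at $u$, in the directions $\hh_1,\dots,\hh_r$, span a cube of $\wh Q$ if and only if the $\hh_i$ are distinct and their ends are pairwise close.

Label each edge by its direction $\hh$ and its leaf $a\in S_\hh$, and orient it towards the centre. Let $\Lambda$ be the graph on these labels in which $(\hh,a)$ and $(\hh',a')$ are adjacent when $\hh\neq\hh'$ and the ends of $\hh$ and $\hh'$ are pairwise close. By the previous paragraph, the labelling is a local isometry $\wh Q\to\Sal_\Lambda$.
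\end{proof}

\begin{prop}\label{prop:pi1}
The complex $\wh Q$ is connected, and $\pi_1(\wh Q)\cong N'/K$.
\end{prop}
\begin{proof}
Set $Q''=N'\backslash X$. By~\eqref{eq:crt}, applied to $Q'$, its vertices correspond to the pairs $(x,m)\in Q'^{(0)}\times M$ with $\xi_c(m)=R_c(x)$ for all $c$. Crossing an edge dual to $\hh$ changes $m$ by $\pm\hh$.

For a chart $(D,\beta)$, let $C(D,\beta)\sq Q''$ be the full subcomplex on the vertices $(x,m)$ with $m\in\beta$. For fixed $D$, these subcomplexes partition the preimage of $C_D$. The shadow of a $\mc Y$--member is a clique. So every component of the preimage of a $\mc Y$--member lies in some $C(D,\beta)$. In particular, the $C(D,\beta)$ cover $Q''$.

We compare this cover with the cover of $\wh Q$ by boxes. Take finitely many charts $(D_i,\beta_i)$, and set $D=\bigcap D_i$ and $\beta=\bigcap\beta_i$. If $\beta=\emptyset$, then the boxes have empty intersection, and so do the $C(D_i,\beta_i)$.

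Suppose instead that $m\in\beta$. The intersection of the boxes is then a product of stars, hence contractible. Moreover, $D\supseteq\supp m$ is a clique, and $\beta=m+M_D$. Choose a vertex $x\in C_D$. The chain $R_c(x)-\xi_c(m)$ has coefficient sum zero and is supported on the connected graph $\Delta_c(C_D)$. So we can modify $m$ by an element of $M_D$ to make $(x,m)$ a vertex of $Q''$. This shows that $\bigcap C(D_i,\beta_i)$ is nonempty.

This intersection is also connected. Indeed, paths in the connected complex $C_D$ lift to it. Two of its vertices over $x$ differ by a cycle in $M_D$, and by~\eqref{eq:crt} this cycle is realised by a loop in $C_D$.

Thus the two covers have the same nerve $\mc N$, and $\wh Q$ is homotopy equivalent to $\mc N$. Since $Q''$ is connected, so is $\mc N$. Since all nonempty intersections in the cover of $Q''$ are connected, $\pi_1(\mc N)$ is the quotient of $N'=\pi_1(Q'')$ by the normal closure of the groups $\pi_1(C(D,\beta))$.

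By Proposition~\ref{prop:loops}, this normal closure is contained in $K$. It contains $\Stab_{N'}(Y)$ for every $Y\in\mc Y$, so it equals $K$.
\end{proof}

The subgroup $N'/K$ has finite index in $G/K$. Hence Lemma~\ref{lem:special} and Proposition~\ref{prop:pi1} complete the proof of Theorem~\ref{A}.

\end{document}
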